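\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Hs{\dot H^s}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Unconditional uniqueness for critical NLS]{On the unconditional uniqueness for critical NLS in $L^\infty(0,T;\dot H^s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of $i\partial_tu+\Delta u+c|u|^\alpha u=0$ in $\R^n$, $n\ge3$, which are only bounded in $\Hs$, $0<s<1$. For the critical power $\alpha=4/(n-2s)$ and every complex $c\notin(0,\infty)$, we prove that such solutions are unique, in the whole range where the nonlinearity is locally integrable. No continuity in time, smallness or symmetry is assumed. For $c>0$ we show that the same statement is equivalent to the unboundedness of the critical norm at every finite blow-up time, a question which we leave open.
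\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Cauchy problem
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u+c|u|^\alpha u=0,\qquad u(0)=\varphi\in\Hs(\R^n),
\end{equation}
with $c\in\C$, $n\ge3$ and $0<s<1$. We regard $\Hs$ as a subspace of $L^p$, $p=\frac{2n}{n-2s}$, and always assume
\begin{equation}\label{range}
0<\alpha\le\min\Big\{\frac4{n-2s},\ \frac{n+2s}{n-2s}\Big\}.
\end{equation}
The first bound comes from scaling, and the second makes $|u|^\alpha u$ locally integrable. A \emph{solution} on an interval $I$ is a distributional solution in $L^\infty_{\rm loc}(I;\Hs)$. We take its weakly continuous representative, which satisfies Duhamel's formula. Uniqueness is \emph{unconditional} if no auxiliary space-time norm is assumed finite.

We call $\alpha=\frac4{n-2s}$ the critical power. It satisfies \eqref{range} exactly when
\begin{equation}\label{crit}
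n\ge4,\ 0<s<1,\qquad\text{or}\qquad n=3,\ \tfrac12\le s<1.
\end{equation}
For this power we put
\[
r=\alpha+2,\qquad \frac2q+\frac nr=\frac2\alpha,\qquad X(I)=L^q(I;L^r),
\]
and call a solution \emph{strong} if it lies in $X$ on compact time intervals. Strong solutions exist locally and are unique in their class \cite{CW,Kato}.

Unconditional uniqueness was first studied by Kato \cite{Kato}, and then by Furioli and Terraneo \cite{FT}, Rogers \cite{Rogers}, and Win and Tsutsumi \cite{WT}. Han and Fang \cite{HF} unified and extended these works. They obtained uniqueness in $L^\infty(0,T;\Hs)$ in part of the subcritical range. For the critical power they obtained it in the smaller class $C([0,T];\Hs)$, in the following cases:
\begin{description}
\item[Case a] $n=3$, $\frac12<s<1$;
\item[Case b] $n=4$, $\frac13<s<1$;
\item[Case c] $n\ge5$, $s_0(n)<s<1$, with an explicit $s_0(n)>0$.
\end{description}
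Further results in this class are due to Lu and Xu \cite{LX} in high dimensions, and to Luo and Zheng \cite{LZ} for $n=3$, $s=\frac12$.

Continuity in time is essential to these critical results. It allows $|u|^\alpha$ to be split, uniformly in time, into a bounded part and a part which is small in $L^{n/2}$. Boundedness in $\Hs$ does not allow this, since a profile of fixed size might emerge from a point. Recently Chen, Holmer and Shen \cite{CHS} removed the continuity assumption for the defocusing energy-critical equation ($s=1$) with $n=3,4$. They use the conserved energy and the global theory of strong solutions. For $0<s<1$ no conserved quantity is known at the critical level. For nonreal $c$, even the mass and the energy are not conserved.

Our aim is to remove the continuity assumption for $0<s<1$. The first step of the argument also gives the following statement.

\begin{thm}\label{T1}
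Let $c\in\C$ and assume \eqref{range}. Unconditional uniqueness holds for \eqref{NLS} in $L^\infty(0,T;\Hs)$ if $\alpha<\frac4{n-2s}$, and in $C([0,T];\Hs)$ if $\alpha=\frac4{n-2s}$.
\end{thm}

The main result is the next one.

\begin{thm}\label{T2}
Let $\alpha=\frac4{n-2s}$, assume \eqref{crit}, and let $c\in\C\setminus(0,\infty)$. Then unconditional uniqueness holds for \eqref{NLS} in $L^\infty(0,T;\Hs)$. Moreover, every solution in this class is strong and belongs to $C([0,T];\Hs)$.
\end{thm}

Thus, for $c\notin(0,\infty)$, uniqueness holds in $L^\infty(0,T;\Hs)$ throughout \eqref{range}. To prove Theorem~\ref{T2} one has to exclude blow-up with bounded critical norm. We do so in the following form.

\begin{thm}\label{T3}
Under the assumptions of Theorem~\ref{T2}, a strong solution on any interval $I$ with $\|u\|_{L^\infty(I;\Hs)}\le A$ satisfies $\|u\|_{X(I)}\le C(A)$.
\end{thm}

\begin{rem}
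For $c<0$, Theorem~\ref{T3} is the critical norm conjecture. Cases with $s\ge\frac12$ were proved by Kenig and Merle \cite{KM}, Murphy \cite{M1,M2}, and Gao and Zhao \cite{GZ}. Radial solutions with $s<\frac12$, $n\ge4$ are treated in \cite{GMY}, and nonradial solutions in dimension three in the recent preprint \cite{3D}. We need all the exponents \eqref{crit}, as well as nonreal $c$ with either sign of $\re c$, so we give a complete proof.
\end{rem}

\begin{rem}
We do not settle the critical case with $c>0$ in $L^\infty(0,T;\Hs)$. By Proposition~\ref{baire} and Remark~\ref{converse}, uniqueness holds there if and only if no strong solution blows up in finite time with bounded $\Hs$ norm.
\end{rem}

The proof has three parts. First, we estimate a solution of the linear equation by its source and its values at \emph{both} ends of the time interval. This allows exponents for which the inhomogeneous Strichartz estimate fails. The estimate combines the double Duhamel idea of \cite{CKSTT2,KV} with the bilinear interpolation of \cite{KT,Foschi}. It shows that a solution is strong once its high frequencies are below a fixed threshold; a criterion of this kind for $s=1$ is used in \cite{CHS}. Second, a Baire category argument reduces Theorem~\ref{T2} to Theorem~\ref{T3}. Third, we prove Theorem~\ref{T3} by the compactness and rigidity method of Kenig and Merle \cite{KM}. For nonreal $c$, a minimal counterexample has Gaussian decay and is excluded by a Carleman estimate. For $c<0$, it is excluded by the linear estimate above and the interaction Morawetz identity of \cite{CKSTT1}.

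\emph{\textbf{Notation:}} We write $\cL=i\partial_t+\Delta$ and $f(u)=-c|u|^\alpha u$, so that the equation reads $\cL u=f(u)$. The norms of $L^b(\R^n)$ and of weak $L^b$ are $\|\cdot\|_b$ and $\|\cdot\|_{b,\infty}$, and $2^*=\frac{2n}{n-2}$. The operators $P_M$, $P_{\le M}$, $P_{>M}$ are smooth Littlewood--Paley projections, and $B_R=\{|x|<R\}$. We set $\delta_hu=u(\cdot+h)-u$, so that
\begin{equation}\label{diff}
\|\varphi\|_{\Hs}^2=C\int\|\delta_h\varphi\|_2^2\,\frac{dh}{|h|^{n+2s}},\qquad
\|\delta_h\varphi\|_2\lesssim|h|^s\|\varphi\|_{\Hs}.
\end{equation}

Section 2 contains the linear estimates and the local theory. In Section 3 we prove Theorem~\ref{T1} and carry out the Baire argument. Theorems~\ref{T2} and \ref{T3} are proved in Section 4.

\section{Preliminaries}

For $0\le\theta\le1$ define
\[
\frac1{p_\theta}=\frac12-\frac\theta n,\qquad\frac1{a_\theta}=\frac1{p_\theta}+\frac2n .
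\]
Thus $p_s=p$ and $p_1=2^*$. The space $S(I)=L^\infty(I;L^2)\cap L^2(I;L^{2^*})$ embeds in every $L^{2/\theta}(I;L^{p_\theta})$, and the Strichartz estimates \cite{KT} state that
\[
\|w\|_{S(I)}\lesssim\|w(t_0)\|_2+\|\cL w\|_{L^{(2/\theta)'}(I;L^{p_\theta'})},\qquad t_0\in I.
\]
We also use the dispersive estimate $\|e^{it\Delta}\|_{L^b\to L^{b'}}\lesssim|t|^{-n(1/b-1/2)}$, $1\le b\le2$. For $1<b<2$ it holds between the weak spaces as well. For $b=a_\theta$ the decay is $|t|^{\theta-2}$.

Let $\Theta=\{\theta\in(0,1):a_\theta\ge1\}$. This is $(0,1)$ if $n\ge4$ and $[\frac12,1)$ if $n=3$. Put $Y_\theta=L^{a_\theta,\infty}$ if $a_\theta>1$, and $Y_\theta=L^1$ if $a_\theta=1$. Put $Z=L^{n/2}$ if $n\ge4$, and let $Z$ be the Lorentz space $L^{3/2,1}$ if $n=3$. H\"older's inequality gives
\begin{equation}\label{holder}
\|Vw\|_{Y_\theta}\lesssim\|V\|_Z\|w\|_{p_\theta,\infty},
\end{equation}
and $Z$ can be replaced by $L^{n/2}$ whenever $a_\theta>1$.

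Given $\theta\in\Theta$, fix $1<\rho<\min\{2,1/\theta\}$. For a function of time set
\[
\cM\phi(t)=\sup_{J\ni t}\Big(\frac1{|J|}\int_J|\phi|^\rho\Big)^{1/\rho},
\]
where $J$ runs over intervals. The operator $\cM$ is sublinear and bounded on $L^2$ and $L^\infty$. Its iterates satisfy $\cM\phi\le\cM^2\phi\le\cM^3\phi$.

\begin{lem}\label{linear}
Let $\theta\in\Theta$, and let $w:I\to L^2$ be bounded and weakly continuous. Let $F=\cL w$, extended by zero outside $I$, and put $\phi(t)=\|F(t)\|_{Y_\theta}$.

{\rm(i)} If $I$ is compact and $\phi\in L^2$, then
\[
\|w\|_{L^2(I;L^{p_\theta,\infty})}\lesssim\|\phi\|_{L^2}+|I|^{\frac{1-\theta}2}\|w\|_{L^\infty(I;L^2)} .
\]

{\rm(ii)} Suppose that $I=\R$, $\phi\in L^\infty$, and $e^{-it\Delta}w(t)\rightharpoonup0$ as $t\to\pm\infty$. Then $w(t)=\sum_{j\in\mathbb Z}w_j(t)$ weakly, where
\[
w_j(t)=-i\int_1^2\int_{t-2^{j+1}\lambda}^{t-2^j\lambda}e^{i(t-t')\Delta}F(t')\,dt'\,d\lambda .
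\]
For every $t$ we have
\begin{gather}
\|w_j(t)\|_2\lesssim2^{\frac{j\theta}2}\,2^{-j}\int_{t-2^{j+2}}^t\cM\phi,\qquad
\|w_j(t)\|_{a_\theta',\infty}\lesssim2^{j(\theta-1)}\cM\phi(t),\label{wj}\\
\|w(t)\|_{p_\theta,\infty}\lesssim\cM^2\phi(t).\label{point}
\end{gather}
\end{lem}

\begin{proof}
For a finite union $E$ of bounded intervals, let $D_E=\int_Ee^{-it\Delta}F(t)\,dt$. By Duhamel's formula, $D_E\in L^2$.

\emph{Step 1.} We show that if $J=[t_1,t_2]$ and $E$ do not overlap, then
\begin{equation}\label{DD}
|\langle D_J,D_E\rangle|\le e_J:=C|J|^\theta\big(\cM\phi(t_1)+\cM\phi(t_2)\big)^2 .
\end{equation}
Let $I_1,I_2$ be intervals of length at most $1$ and at distance at least $\frac12$, and consider
\[
\int_{I_1}\int_{I_2}\langle e^{-it\Delta}F_1(t),e^{-it'\Delta}F_2(t')\rangle\,dt'\,dt .
\]
By the dispersive estimate, this form is bounded on $L^1L^b\times L^1L^b$ for $1\le b\le2$. By the Strichartz estimates, it is bounded on $L^2L^{b_1}\times L^2L^{b_2}$ for $b_1,b_2\in[a_1,2]$. Suppose that $a_\theta>1$, and interpolate with a small weight on the second bound. We obtain boundedness on $L^\rho L^{b_1}\times L^\rho L^{b_2}$ for all $(b_1,b_2)$ near $(a_\theta,a_\theta)$. Since $Y_\theta\subset L^{b_1}+L^{b_2}$ for $b_1<a_\theta<b_2$, the form is bounded on $L^\rho Y_\theta\times L^\rho Y_\theta$. If $a_\theta=1$, this follows directly from the first bound.

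To prove \eqref{DD} we may replace $F$ by $P_{\le M}F$ and afterwards let $M\to\infty$, so all integrals converge absolutely. By symmetry it suffices to treat $t_2=0$ and $E\subset[0,\infty)$. For dyadic $\ell$, the set of $t\le0\le t'$ with $\ell/2<\max\{-t,t'\}\le\ell$ consists of two rectangles $I_1\times I_2$ of the above type, dilated by $\ell$. By scaling, its contribution is at most
\[
C\ell^\theta\min\{1,|J|/\ell\}^{1/\rho}\,\cM\phi(0)^2 .
\]
Since $0<\theta<1/\rho$, summation over $\ell$ gives \eqref{DD}.

\emph{Step 2: proof of} (ii). The series for $w$ telescopes. We have $D_{[-T,T]}\rightharpoonup0$ as $T\to\infty$, so \eqref{DD} with $E=[-T,T]\setminus J$ gives $\|D_J\|_2^2\le e_J$. Averaging in $\lambda$ yields the first bound in \eqref{wj}. The second is the dispersive estimate. Hence, for every $j_0$,
\[
2^{-j_0\theta/2}\Big\|\sum_{j\le j_0}w_j(t)\Big\|_2+2^{j_0(1-\theta)}\Big\|\sum_{j>j_0}w_j(t)\Big\|_{a_\theta',\infty}\lesssim\cM^2\phi(t).
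\]
This proves \eqref{point}, because $(L^2,L^{a_\theta',\infty})_{\theta/(2-\theta),\infty}=L^{p_\theta,\infty}$.

\emph{Step 3: proof of} (i). Call an interval $J$ large if $\|D_J\|_2^2>2e_J$. For a finite family of nonoverlapping large intervals, put $\sigma=\sum\|D_J\|_2^2$ and $D=\sum D_J$. By \eqref{DD},
\[
\|D\|_2^2\le\tfrac32\sigma,\qquad\re\langle D,D_I\rangle\ge\tfrac12\sigma .
\]
Therefore $\sigma\le6\|D_I\|_2^2$. Define $\beta_\ell(t)=\|D_J\|_2$ if $J=[t-2\ell,t-\ell]$ is large, and $\beta_\ell(t)=0$ otherwise. Summing over each coset of $\ell\mathbb Z$ and integrating, we get $\|\beta_\ell\|_{L^2}\lesssim\ell^{1/2}\|w\|_{L^\infty L^2}$.

With $t_0=\min I$ we have $w(t)=e^{i(t-t_0)\Delta}w(t_0)+\sum_{2^j\le|I|}w_j(t)$ on $I$. The bounds \eqref{wj} remain true if $\int_1^2\beta_{2^j\lambda}(t)\,d\lambda$ is added to the first one. As in Step 2,
\[
\Big\|\sum_jw_j(t)\Big\|_{p_\theta,\infty}\lesssim\cM^2\phi(t)+\sum_{2^j\le|I|}2^{-j\theta/2}\int_1^2\beta_{2^j\lambda}(t)\,d\lambda .
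\]
Take the $L^2$ norm in time, and apply the Strichartz estimate to the free term.
\end{proof}

Let $\omega>0$ be nondecreasing on $(0,\infty)$, with $\omega(\ell)/\ell$ nonincreasing. For functions of time we set
\[
\|g\|_\omega^2=\sup_I\frac1{\omega(|I|)}\int_I|g|^2 .
\]

\begin{lem}\label{max}
We have $\|\cM g\|_\omega\le C\|g\|_\omega$, with $C$ independent of $\omega$.
\end{lem}

\begin{proof}
Given $I$, apply the $L^2$ bound to $g1_{3I}$ and use $\omega(3|I|)\le3\omega(|I|)$. The remaining part of $g$ is seen from $I$ only by intervals of length at least $|I|$. So the square of its maximal function is at most $\|g\|_\omega^2\,\omega(|I|)/|I|$ on $I$.
\end{proof}

In the rest of this section $\alpha$ is critical. Define $\gamma>2$ by $\frac2\gamma=\frac n2-\frac nr$. Then $S\subset L^\gamma L^r$ and
\[
\frac1\gamma-\frac1q=\frac s2,\qquad\frac\alpha q=1-\frac2\gamma,\qquad q>\alpha+1 .
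\]
Put $W(I)=L^{q/(\alpha+1)}(I;L^{r'})$ and $[\varphi]=\|e^{it\Delta}\varphi\|_{X(\R)}$. The Strichartz and Sobolev inequalities give $[\varphi]\lesssim\|\varphi\|_{\Hs}$. The dispersive, Hardy--Littlewood--Sobolev and H\"older inequalities give
\begin{equation}\label{XW}
\begin{gathered}
\|u\|_{X(I)}+\sup_{t\in I}\,[u(t)]\lesssim[u(t_0)]+\|\cL u\|_{W(I)},\\
\|f(u)-f(v)\|_W\lesssim(\|u\|_X+\|v\|_X)^\alpha\|u-v\|_X .
\end{gathered}
\end{equation}
We also need the refined Sobolev inequality \cite{GMO},
\begin{equation}\label{GMO}
\|\varphi\|_p\lesssim\Big(\sup_MM^{-\frac np}\|P_M\varphi\|_\infty\Big)^{1-\frac2p}\|\varphi\|_{\Hs}^{\frac2p}\lesssim[\varphi]^{1-\frac2p}\|\varphi\|_{\Hs}^{\frac2p}.
\end{equation}
For the second inequality, write $P_1\varphi(0)=\int_0^1\langle e^{it\Delta}\varphi,e^{it\Delta}\psi\rangle\,dt$ with a Schwartz function $\psi$, and then translate and rescale.

\begin{lem}[Local theory]\label{local}
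Each $\varphi\in\Hs$ generates a unique maximal strong solution $u\in C((T_-,T_+);\Hs)$. There is $\eta_0>0$ such that, if $0\in I$ and $\|e^{it\Delta}\varphi\|_{X(I)}\le\eta_0$, then $u$ exists on $I$ and $\|u\|_{X(I)}\le1$. For $t_0\in I\subset(T_-,T_+)$,
\begin{equation}\label{persist}
\|\delta_hu\|_{S(I)}\le C(\|u\|_{X(I)})\,\|\delta_hu(t_0)\|_2 .
\end{equation}
If $\|u\|_{X(0,T_+)}<\infty$, then $T_+=\infty$ and $e^{-it\Delta}u(t)$ converges in $\Hs$ as $t\to\infty$. The same holds at $T_-$.
\end{lem}

\begin{proof}
We recall the standard argument \cite{CW,Kato}. By \eqref{XW}, the integral equation is solved by contraction in $X$. On bounded intervals $X\subset L^\gamma L^r$, and
\[
\|\delta_hf(u)\|_{L^{\gamma'}L^{r'}}\lesssim\|u\|_X^\alpha\|\delta_hu\|_{L^\gamma L^r}.
\]
The Strichartz estimates and a subdivision of $I$ give \eqref{persist}. They also show that $e^{-it\Delta}\delta_hu(t)$ is continuous in $L^2$, and has limits at the ends of $I$, when $u\in X(I)$. The corresponding statements in $\Hs$ follow from \eqref{diff} by dominated convergence.
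\end{proof}

If $v\in L^\infty L^2\cap L^\gamma L^r$ and $\cL v\in L^{\gamma'}L^{r'}$, mollification gives the mass identity
\begin{equation}\label{mass}
\frac d{dt}\|v\|_2^2=2\im\int\bar v\,\cL v .
\end{equation}
It applies to $P_{>\mu}u$ for every strong solution $u$, and to $u$ itself if $u\in L^\infty_{\rm loc}L^2$.

The next lemma is a Carleman estimate of the kind used in \cite{KPV,IK}, combined with the conformal transformation as in \cite{EKPV}.

\begin{lem}\label{carleman}
Let $\lambda>0$ and $z=x_1/(1+t)$. Suppose that $u\in C([0,T];L^2)$, $u(0)=0$ and $e^{\lambda z}u\in L^1(0,T;L^2)$. Then, uniformly in $\lambda$ and $T$,
\[
\|e^{\lambda z}u\|_{L^\gamma(0,T;L^r)}\lesssim\|(e^{\lambda z}u)(T)\|_2+\|e^{\lambda z}\cL u\|_{L^{\gamma'}(0,T;L^{r'})}.
\]
\end{lem}

\begin{proof}
The substitution
\[
u(t,x)=(1+t)^{-\frac n2}e^{\frac{i|x|^2}{4(1+t)}}\,\tilde u\Big(\frac t{1+t},\frac x{1+t}\Big)
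\]
preserves the three norms and turns $z$ into $x_1$. The function $w=e^{\lambda x_1}\tilde u$ solves $(\cL-2\lambda\partial_1+\lambda^2)w=e^{\lambda x_1}\cL\tilde u$. Integrate this equation forward from the initial time on the frequencies $\xi_1<0$, and backward from the final time on $\xi_1>0$. In both cases the propagator over a time $\tau$ is $e^{i\tau(\Delta+\lambda^2)}e^{-2\lambda|\tau||D_1|}$. The last factor is convolution with a Poisson kernel, hence a contraction on $L^r$. The two frequency projections are bounded on $L^2$ and $L^{r'}$. Now apply the Strichartz estimate to the boundary term, and the dispersive and Hardy--Littlewood--Sobolev inequalities to the source.
\end{proof}

Finally we recall the interaction Morawetz identity \cite{CKSTT1,CKSTT2}. Let $v$ be smooth and sufficiently decaying, and put $\varrho=|v|^2$, $\mathbf j=\im(\bar v\nabla v)$. Suppose that
\[
2\re(\overline{\cL v}\,\nabla v)-\nabla\re(\overline{\cL v}\,v)=-\nabla\Pi+\mathbf b .
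\]
Then, with summation over repeated indices,
\begin{gather*}
\partial_t\varrho+2\operatorname{div}\mathbf j=2\im(\bar v\cL v),\\
\partial_t\mathbf j_k+2\partial_l\re(\partial_k\bar v\,\partial_lv)-\tfrac12\partial_k\Delta\varrho=-\partial_k\Pi+\mathbf b_k .
\end{gather*}
For an even weight $\Phi$, evaluated at $x-y$, it follows that
\begin{equation}\label{mor}
\begin{split}
\frac d{dt}\iint\nabla\Phi\cdot\mathbf j(x)\varrho(y)={}&2\iint\partial_{kl}\Phi\,\big[\re(\partial_k\bar v\,\partial_lv)(x)\varrho(y)-\mathbf j_k(x)\mathbf j_l(y)\big]\\
&-\frac12\iint\Delta^2\Phi\,\varrho(x)\varrho(y)+\iint\Delta\Phi\,\Pi(x)\varrho(y)\\
&+\iint\nabla\Phi\cdot\big[\mathbf b(x)\varrho(y)+2\mathbf j(x)\im(\bar v\cL v)(y)\big].
\end{split}
\end{equation}
A ball about the origin on which $\Phi=|\cdot|$ contributes nonnegatively to the first two terms. For the first term, symmetrize in $x,y$ and use the Cauchy--Schwarz inequality. For the second, use that $-\Delta^2|x|$ is a positive measure when $n\ge3$.

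\section{The proof of Theorem~\ref{T1} and a criterion for uniqueness}

\subsection{Regularity below a threshold}

\begin{prop}\label{reg}
There is $\eps_0=\eps_0(n,s,\alpha,c)>0$ with the following property. Let $u$ be a solution on a compact interval $I$ such that, for some $K>0$,
\begin{equation}\label{small}
\sup_{t\in I}\big\|(|u(t)|^\alpha-K)_+\big\|_Z\le\eps_0 .
\end{equation}
Then $u\in L^2(I;L^{2^*})$. If $\alpha$ is critical, then $u$ is strong.
\end{prop}

\begin{proof}
Put $V=(|u|^\alpha-K)_+$ and $w=\delta_hu$. We can write $\cL w=F_1+F_2$ with
\[
|F_1|\lesssim\big(V+V(\cdot+h)\big)|w|,\qquad|F_2|\lesssim K|w| .
\]
By \eqref{diff}, the Duhamel integral of $F_2$ is $O(|h|^s)$ in $S(I)$. Subtract it from $w$, and apply Lemma~\ref{linear}(i) and \eqref{holder}. If $\theta\in\Theta$ and $F_1\in L^2(I;Y_\theta)$, we find that $w\in L^2L^{p_\theta,\infty}$ and
\[
\|w\|_{L^2L^{p_\theta,\infty}}\le C_\theta\,\eps_0\|w\|_{L^2L^{p_\theta,\infty}}+C(\theta,u,K,I)|h|^s .
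\]
For small $\eps_0$ we absorb the first term. The function $P_Mu$ is the integral of $\delta_hu$ against a Schwartz kernel at scale $1/M$, so $\|P_Mu\|_{L^2L^{p_\theta,\infty}}\lesssim M^{-s}$. If also $\theta\ge s$, Bernstein's inequality gives
\[
u\in L^2(I;L^{p_{\theta_1}}),\qquad\theta_1=\min\{\theta+s/2,\,1\},
\]
the low frequencies being controlled by $u\in L^\infty L^p$. If $\theta_1<1$, then $F_1\in L^2Y_{\theta_1}$ for every $h$, and we repeat the argument.

If $s\in\Theta$, we start at $\theta=s$, since $w\in L^\infty L^p$. Otherwise $n=3$ and $s<\frac12$, and we start at $\theta=\frac12$. Indeed, $F_1(t)$ is bounded in $L^{p/(\alpha+1)}$ and vanishes outside a set of bounded measure, so $F_1\in L^\infty L^1$. We reach $u\in L^2L^{2^*}$ after a number of steps depending only on $s$. This fixes $\eps_0$.

Now $w\in S(I)$. Estimate $F_1$ in $L^2L^{a_1}$ and $F_2$ in $L^1L^2$. After decreasing $\eps_0$, the Strichartz estimates on short subintervals give $\|\delta_hu\|_{S(I)}\le C(K,I)\|\delta_hu(t_0)\|_2$. If $\alpha$ is critical, \eqref{diff} and Minkowski's inequality then give $u\in L^q(I;\dot B^s_{p_{2/q},2})\subset X(I)$.
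\end{proof}

For critical $\alpha$ we have $\||\varphi|^\alpha\|_Z\lesssim\|\varphi\|_{\Hs}^\alpha$, because $\Hs\subset L^{p,2}$, and $\alpha\ge2$ when $n=3$. Also $P_{\le M}u$ is bounded. Hence there is $\eps_1>0$ such that \eqref{small} follows from
\begin{equation}\label{high}
\sup_{t\in I}\|P_{>M}u(t)\|_{\Hs}\le\eps_1\quad\text{for some }M .
\end{equation}

\subsection{The proof of Theorem~\ref{T1}}
Let $u,v$ be solutions in the stated class with the same datum. Both satisfy \eqref{small} for large $K$. In the subcritical case this holds because $|u|^\alpha$ is bounded in $L^{p/\alpha}$ and $p/\alpha>n/2$. In the critical case, \eqref{high} follows from the compactness of the trajectory. So $w=u-v\in L^2L^{2^*}$.

We check that $w\in L^\infty L^2$. We know that $P_{>1}w\in L^\infty(L^2\cap L^p)$. Suppose that $w\in L^\infty L^m$, beginning with $m=p$. Then $\cL w\in L^\infty L^b$, where $\frac1b=\frac1m+\frac\alpha p$. The operators $P_{\le1}e^{it\Delta}$, $|t|\le T$, are uniformly bounded on $L^b$, so $w\in L^\infty L^{\max\{b,2\}}$. If $b>2$, we repeat the step with $m=b$. Here $b\ge1$ at the first step by \eqref{range}, and at later steps because then $1/m$ and $\alpha/p$ are less than $\frac12$. The process ends after finitely many steps.

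Thus $w\in S(0,T)$, and the Strichartz estimates give
\[
\|w\|_{S(0,\tau)}\le C(\eps_0+K\tau)\|w\|_{S(0,\tau)} .
\]
Taking $\eps_0$ and $\tau$ small, we get $w=0$ on $[0,\tau]$. Iteration gives $u=v$. \qed

\subsection{The Baire argument}

\begin{prop}\label{baire}
Let $\alpha$ be critical and $c\in\C$. Suppose that every strong solution in $L^\infty(I;\Hs)$ on a bounded open interval $I$ belongs to $X(I)$. Then every solution in $L^\infty(0,T;\Hs)$ is strong on $[0,T]$.
\end{prop}

\begin{proof}
Let $u$ be such a solution. Let $\Sigma$ be the set of times having no neighborhood in $[0,T]$ on which $u\in X$. This set is closed; suppose that it is nonempty. By hypothesis, $u$ is strong on the closure of each component of $[0,T]\setminus\Sigma$. Define
\[
\Omega_M(\varphi)^2=\int_{|h|\le1/M}\|\delta_h\varphi\|_2^2\,\frac{dh}{|h|^{n+2s}} .
\]
This seminorm is weakly lower semicontinuous on $\Hs$, and tends to zero as $M\to\infty$. By Plancherel's theorem, $\|P_{>M}\varphi\|_{\Hs}\lesssim\Omega_M(\varphi)$.

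Fix a small $\eta>0$. The closed sets $\{t\in\Sigma:\Omega_M(u(t))\le\eta\}$, $M\in\mathbb N$, cover $\Sigma$. By Baire's theorem, there are $M$ and a relatively open interval $J\subset[0,T]$ meeting $\Sigma$ such that $\Omega_M(u(t))\le\eta$ on $\Sigma\cap J$. For $t_0\in\Sigma\cap J$, splitting at frequency $M$ gives
\[
\|e^{i(t-t_0)\Delta}u(t_0)\|_{X(J)}\le C\eta+C_M|J|^{1/q}\|u\|_{L^\infty\Hs}.
\]
We shrink $J$ around a point of $\Sigma$ until the right side is at most $\eta_0$.

Each $t\in J\setminus\Sigma$ lies in a component of $[0,T]\setminus\Sigma$ with an endpoint $t_0\in\Sigma\cap J$. Between $t_0$ and $t$, the function $u$ is the strong solution with datum $u(t_0)$, so its $X$ norm there is at most $1$. By \eqref{persist}, $\Omega_M(u(t))\le C\eta$. Hence \eqref{high} holds on all of $J$ if $\eta$ is small. By Proposition~\ref{reg}, $u$ is strong on $J$. This contradicts $\Sigma\cap J\ne\emptyset$.
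\end{proof}

\begin{rem}\label{converse}
For real $c$, the hypothesis of Proposition~\ref{baire} is also necessary for uniqueness. If it fails, time reversal and translation give a strong solution on some $(0,T]$ which is bounded in $\Hs$ and is not in $X(0,T)$. By the equation, it has a weak limit $\varphi$ at $t=0$. It is then a solution on $[0,T]$ which differs, on every interval $[0,\tau]$, from the strong solution with datum $\varphi$.
\end{rem}

\section{The proof of Theorems~\ref{T2} and \ref{T3}}

Theorem~\ref{T2} follows from Theorem~\ref{T3}, Proposition~\ref{baire} and Lemma~\ref{local}. Theorem~\ref{T3} is clear for $c=0$. We suppose that it fails for some $c\notin[0,\infty)$ and derive a contradiction. By \emph{symmetries} we mean translations and the scalings $u\mapsto\lambda^{2/\alpha}u(\lambda^2t,\lambda x)$.

\subsection{Minimal solutions}
An \emph{approximate sequence} is a sequence $u_k\in C(I_k;\Hs)\cap X(I_k)$, with $I_k$ compact, such that $\|\cL u_k-f(u_k)\|_{W(I_k)}\to0$. Its \emph{size} is $\limsup\|u_k\|_{L^\infty(I_k;\Hs)}$. Let $A_*$ be the infimum of the sizes of approximate sequences with $\|u_k\|_{X(I_k)}\to\infty$. By assumption $A_*<\infty$. Diagonal arguments show that the infimum is attained, and that
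\begin{equation}\label{below}
\limsup\|u_k\|_{X(I_k)}\le C(A)\quad\text{if the size is at most }A<A_* .
\end{equation}
From now on constants may depend on $A_*$.

We need two further facts. First, \eqref{XW} and a continuity argument show that, for small $\eta$ and $t_k\in I_k$,
\begin{equation}\label{sd}
\limsup\,[u_k(t_k)]\le\eta\ \Longrightarrow\ \limsup\Big(\|u_k\|_{X(I_k)}+\sup_{I_k}\,[u_k(t)]\Big)\le C\eta .
\end{equation}
Second, if the size is at most $A_*$, $k$ is large and $J\subset I_k$, then
\begin{equation}\label{conc}
\|u_k\|_{X(J)}=1\ \Longrightarrow\ \|u_k\|_{L^\infty(J;L^p)}\gtrsim1 .
\end{equation}
To see this, take $r_1$ slightly larger than $r$, and let $\frac2{q_1}+\frac n{r_1}=\frac2\alpha$. By Foschi's estimates \cite{Foschi} (the nonsharp case of \cite[Lemma 2.1]{HF}), the Duhamel operator maps $W$ boundedly into $L^{q_1}L^{r_1}$. So $\|u_k\|_{L^{q_1}(J;L^{r_1})}\lesssim1$. Since $X$ lies between this space and $L^\infty L^p$, H\"older's inequality gives \eqref{conc}.

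A \emph{minimal solution} is a maximal strong solution which is bounded by $A_*$ in $\Hs$ and has infinite $X$ norm near both ends of its lifespan.

\begin{lem}\label{PS}
Let $u_k$ be an approximate sequence of size $A_*$, with $0\in I_k$, whose $X$ norms tend to infinity on both sides of $0$. Suppose that $u_k(0)\rightharpoonup\varphi\ne0$. Then the maximal strong solution $U$ with datum $\varphi$ is minimal. Along a subsequence, for every compact interval $J$ in the lifespan of $U$,
\begin{equation}\label{conv}
\|u_k-U\|_{X(J)}+\sup_{t\in J}\big([u_k(t)-U(t)]+\|u_k(t)-U(t)\|_p\big)\to0 .
\end{equation}
\end{lem}

\begin{proof}
We treat positive times. By \eqref{sd}, $\sigma=\inf_t\|U(t)\|_{\Hs}$ is positive. For $L\in\mathbb N$, choose $\tau_k$ with $\|u_k\|_{X(0,\tau_k)}=L$. Passing to a diagonal subsequence, we may assume that $\tau_k\to\tau=\tau(L)\in[0,\infty]$ for every $L$. Fix $L$ for the moment.

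For a Schwartz function $\psi$, the dispersive estimate shows that $e^{it\Delta}\psi$ belongs to the dual of $W(\R)$. So the functions $e^{-it\Delta}u_k(t)$ are weakly equicontinuous on $[0,\tau_k]$. By the theorems of Ascoli and Rellich, a subsequence of $u_k$ converges weakly at each time of $[0,\tau)$, and almost everywhere in space-time. The limit is a solution in $X(0,\tau)$, so it equals $U$. By Lemma~\ref{local}, either $\tau<T_+$, or $\tau=T_+=\infty$ and $e^{-it\Delta}U(t)$ converges. In both cases $z_k=u_k-U$ is defined on $[0,\tau_k]$ for large $k$, and on these intervals $e^{-it\Delta}U(t)$ stays in a fixed compact subset of $\Hs$.

For every $\eta>0$,
\[
|f(u_k)-f(z_k)-f(U)|\le\eta|z_k|^{\alpha+1}+C_\eta|U|^{\alpha+1}.
\]
As in the Brezis--Lieb lemma \cite{BL}, dominated convergence shows that the left side tends to zero in $W(0,\tau_k)$. Thus $z_k$ is an approximate sequence.

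Next, $1_{(0,\tau_k)}\cL z_k\rightharpoonup0$ in $W$. The restrictions of $e^{it\Delta}\psi$ to the intervals $(0,t_1)$, $t_1>0$, form a precompact set in the dual of $W$. By Duhamel's formula, $e^{-it\Delta}z_k(t)\rightharpoonup0$ uniformly on $[0,\tau_k]$. Therefore, uniformly on these intervals,
\begin{equation}\label{pyth}
\|z_k(t)\|_{\Hs}^2=\|u_k(t)\|_{\Hs}^2-\|U(t)\|_{\Hs}^2+o(1).
\end{equation}
The size of $z_k$ is thus at most $(A_*^2-\sigma^2)^{1/2}$. By \eqref{below}, $\|U\|_{X(0,\tau(L))}\ge L-C$, with $C$ independent of $L$. Hence $\|U\|_{X(0,T_+)}=\infty$, $\tau(L)\uparrow T_+$, and $\|U(t)\|_{\Hs}\le A_*$ on $[0,T_+)$.

By the definition of $A_*$, for each $\eta>0$ there is $t_*\in[0,T_+)$ with $\|U(t_*)\|_{\Hs}^2\ge A_*^2-\eta^2$. Take any $L$ with $\tau(L)>t_*$. By \eqref{pyth}, $\limsup\|z_k(t_*)\|_{\Hs}\le\eta$. Apply \eqref{sd} to $z_k$, and use \eqref{GMO}. Since $\eta$ is arbitrary, \eqref{conv} follows.
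\end{proof}

By \eqref{GMO}, a bounded sequence in $\Hs$ whose $L^p$ norms are bounded below has a nonzero weak limit point after applying symmetries. Take an approximate sequence attaining $A_*$, and use \eqref{conc} on a subinterval having large $X$ norm on both sides. Lemma~\ref{PS} then shows that minimal solutions exist.

Let $u$ be minimal, and let $u(t)^*$ be the decreasing rearrangement of $|u(t)|$. Define the scale $N(t)$ by
\[
\int_0^{N(t)^{-n}}\big(u(t)^*\big)^p=\tfrac12\|u(t)\|_p^p .
\]
It depends continuously on $u(t)\in L^p\setminus\{0\}$. Let $x(t)$ be the center of a ball of radius $1/N(t)$ on which the $L^p$ norm of $u(t)$ is largest. We call $u$ \emph{normalized} if $N(0)=1$ and $x(0)=0$. The symmetries allow us to normalize $u$ at any time of its lifespan.

\begin{lem}\label{compact}
{\rm(i)} Every sequence of normalized minimal solutions has a subsequence which converges, in the sense of \eqref{conv}, to a normalized minimal solution.

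{\rm(ii)} If $u$ is minimal, then $e^{-it\Delta}u(t)\rightharpoonup0$ at both ends of its lifespan. If an endpoint $T$ is finite, then $N(t)\gtrsim|t-T|^{-1/2}$ and $\|u(t)\|_2\lesssim|t-T|^{s/2}$.
\end{lem}

\begin{proof}
(i) We first show that $\|u(t)\|_p\gtrsim1$ for all minimal solutions and all times. Suppose that $\|u_k(t_k')\|_p\to0$. By \eqref{conc}, there are $t_k\ge t_k'$ with $\|u_k\|_{X(t_k',t_k)}\le1$ and $\|u_k(t_k)\|_p\gtrsim1$. Using the symmetries and Lemma~\ref{PS}, we may assume that $t_k=0$ and that $u_k$ converges to a minimal solution $U$. By the convergence in $X$, the times $t_k'$ stay in a compact part of the lifespan of $U$. Then $U$ vanishes at some time, which is impossible.

Now let $u_k$ be normalized. After applying symmetries, a subsequence of $u_k(0)$ converges in $L^p$ to a nonzero limit. The normalization forces these symmetries to stay in a compact set. So Lemma~\ref{PS} applies to a subsequence of $u_k$ itself.

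(ii) By (i), the lifespans of normalized minimal solutions contain a fixed neighborhood of $0$. This gives the lower bound for $N$. Let $t_k$ tend to an endpoint. By (i), along a subsequence, $u(t_k)=\varphi_k+\psi_k$, where $[\psi_k]\to0$ and $\varphi_k$ is a fixed function rescaled by $N(t_k)$ and translated. By \eqref{GMO}, $e^{-it_k\Delta}\psi_k\to0$ in $L^p$. If $N(t_k)$ tends to $0$ or $\infty$, then $e^{-it_k\Delta}\varphi_k\rightharpoonup0$ by frequency separation. If $N(t_k)\sim1$, then $|t_k|\to\infty$, and the same follows from the dispersive estimate.

If $T$ is finite, use Duhamel's formula from $T$. Since $f(u)$ is bounded in $L^{a_s}$, Bernstein's inequality gives $\|P_Mu(t)\|_2\lesssim\min\{|t-T|M^{2-s},M^{-s}\}$. Sum over dyadic $M$.
\end{proof}

In particular, by (i), every normalized minimal solution satisfies
\begin{equation}\label{lower}
\|u(0)\|_{L^r(B_1)}\gtrsim\|u(0)\|_{L^2(B_1)}\gtrsim1 .
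\end{equation}

\subsection{The case of nonreal $c$}
Replacing $u(t)$ by $\bar u(-t)$ changes $c$ to $\bar c$, so we may assume $\im c<0$.

\subsubsection{\textbf{The self-similar scale}}
By \eqref{mass}, the mass is nondecreasing when it is finite. Lemma~\ref{compact}(ii) therefore shows that $T_+=\infty$ for every minimal solution. By compactness, for each $L$,
\begin{equation}\label{const}
N(t')\sim_LN(t)\quad\text{if}\quad0\le t'-t\le LN(t)^{-2}.
\end{equation}
Fix a minimal solution $u$. By \eqref{mass} and Bernstein's inequality,
\[
\frac d{dt}\|P_{>\mu}u\|_2^2=2|\im c|\,\|u\|_r^r+O(\mu^{2-2s}),\qquad\|P_{>\mu}u\|_2^2\lesssim\mu^{-2s}.
\]
By \eqref{lower}, $\|u(t)\|_r^r\gtrsim N(t)^{2-2s}$. Integrating over an interval $I$ with $\mu=|I|^{-1/2}$, we obtain $\int_IN^{2-2s}\lesssim|I|^s$.

If $t_1$ minimizes $N$ on $I=[t_0,t]$, it follows that $N(t_1)^2|I|\lesssim1$. By \eqref{const}, $N(t)\lesssim(t-t_0)^{-1/2}$. Hence $T_-$ is finite, say $T_-=0$. With Lemma~\ref{compact}(ii) we get
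\[
N(t)\sim t^{-1/2},\qquad\|u(t)\|_2\lesssim t^{s/2}.
\]
Compactness also gives $|x(t')-x(t)|\lesssim\sqrt t$ for $t\le t'\le2t$. So $x(t)$ converges as $t\to0$, and after a translation $|x(t)|\lesssim\sqrt t$. By Lemma~\ref{compact}(i), we now have $\sup_T\|u\|_{X(T,2T)}<\infty$ and
\[
\eps(R):=\sup_{T>0,\ |e|=1}\big\|1_{\{x\cdot e\ge R\sqrt t\}}u\big\|_{X(T,2T)}\to0\quad\text{as }R\to\infty .
\]

\subsubsection{\textbf{Gaussian decay}}
We claim that there is $\kappa_0>0$ such that
\begin{equation}\label{rec}
\eps(R)\le C\eps(R')^{\alpha+1}+Ce^{-\kappa_0(R-R')^2},\qquad R>R'>0 .
\end{equation}
Take $e=e_1$, and define
\[
\chi_\pm(\xi_1)=\pi^{-1/2}\int_{\pm(\nu-R/4)>0}e^{-(\xi_1-\nu)^2}\,d\nu .
\]
These monotone multipliers add up to $1$, and are bounded on $L^{r'}$ uniformly in $R$. By Lemma~\ref{compact}(ii), with $\tau=1-t'$,
\[
u(1)=-i\int_0^1e^{i\tau\Delta}\chi_-(D_1)f(u(t'))\,dt'+i\int_1^\infty e^{i\tau\Delta}\chi_+(D_1)f(u(t'))\,dt'
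\]
in the weak sense. Let $K_\tau(y)$ be the one-dimensional kernel of $e^{i\tau\partial_1^2}\chi_-(D_1)$ if $\tau>0$, and of $e^{i\tau\partial_1^2}\chi_+(D_1)$ if $\tau<0$. Compute the evolution of each Gaussian and substitute $\sigma=y-2\nu\tau$. This gives
\[
|K_\tau(y)|=\frac C{|\tau|\,|1+i\tau|^{1/2}}\Big|\int_d^\infty e^{-\zeta\sigma^2}d\sigma\Big|,\qquad d=y-\frac{R\tau}2,\quad\zeta=\frac i{4\tau(1+i\tau)} .
\]
Here $\re\zeta=\frac1{4(1+\tau^2)}$. For $d\ge0$, moving the contour to $d+\zeta^{-1/2}[0,\infty)$ yields
\[
|K_\tau(y)|\lesssim|\tau|^{-1/2}\exp\Big(-\frac{d^2}{4(1+\tau^2)}\Big).
\]

Let $y=x_1-x_1'$, where $x_1\ge R$ and $x_1'\le R'\sqrt{t'}$. Since $\sqrt{t'}\le1-\tau/2$, we have $d\ge(R-R')(1-\tau/2)$. As $\tau<1$, it follows that $d^2\ge\frac18(R-R')^2(1+\tau^2)$. Between these two half-spaces, the $n$-dimensional kernel is therefore $O(|\tau|^{-n/2}e^{-(R-R')^2/32})$. Interpolate this with the $L^2$ bound, and use the ordinary dispersive estimate on $x_1'>R'\sqrt{t'}$. We obtain
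\begin{multline*}
\|u(t)\|_{L^r(x_1\ge R\sqrt t)}\\
\lesssim\int_0^\infty|t-t'|^{-\frac2\gamma}\Big(\|u(t')\|_{L^r(x_1\ge R'\sqrt{t'})}^{\alpha+1}+e^{-\kappa_0(R-R')^2}\|u(t')\|_r^{\alpha+1}\Big)dt'
\end{multline*}
for $t=1$, and by scaling for all $t>0$. Take the norm in $L^q(T,2T)$ and split the integral into blocks $t'\sim2^jT$. The blocks with $|j|\le2$ are handled by the Hardy--Littlewood--Sobolev inequality. By H\"older's inequality, the others carry the summable factors $2^{-j/q}$ for $j>2$ and $2^{j(1-(\alpha+1)/q)}$ for $j<-2$. This proves \eqref{rec}.

Choose $\beta>1$ with $\beta^2<\alpha+1$, and then $L>0$ with $2Ce^{-(\alpha+1-\beta^2)L}\le1$. Choose $R_0$ so large that $\eps(R_0)\le e^{-L}$ and $\kappa_0(\beta-1)^2R_0^2\ge(\alpha+1)L$. By \eqref{rec} and induction, $\eps(\beta^kR_0)\le e^{-L\beta^{2k}}$ for all $k\ge0$. Hence, for some $\kappa>0$,
\begin{equation}\label{gauss}
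\sup_{T>0}\big\|e^{\kappa|x|^2/t}u\big\|_{X(T,2T)}<\infty .
\end{equation}

\subsubsection{\textbf{The vanishing of $u$}}
Let $z=x_1/(1+t)$, and let $b_0\le\infty$ be the essential supremum of $z$ on $\{u\ne0\}$. Suppose that $b_0>0$. On $\{z>b\}$ with $b>0$ we have $|x|^2/t\ge b^2(t+1/t)$. So \eqref{gauss} gives $1_{\{z>b\}}u\in X(0,\infty)$. By dominated convergence, we can choose $b\in(0,b_0)$ so that this norm is as small as we wish.

Let $\lambda\ge1$. By \eqref{gauss}, there is $T\in[\lambda^2,2\lambda^2]$ with $\|e^{\kappa|x|^2/T}u(T)\|_r\lesssim T^{-1/q}$. At that time $\lambda z\le|x|/\sqrt T$, so H\"older's inequality gives $\|(e^{\lambda z}u)(T)\|_2\lesssim T^{s/2}$.

At all times $\lambda z\le\kappa|x|^2/(2t)+C\lambda^2$. Also, the $L^\gamma L^r$ norm on $(T',2T')$ is at most $(T')^{s/2}$ times the $X$ norm. Summing over dyadic $T'$, we see that $e^{\lambda z}u$ lies in $L^\gamma L^r\cap L^1L^2$ on $(0,T)$, and that on this interval
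\[
\|e^{\lambda z}f(u)\|_{L^{\gamma'}L^{r'}}\lesssim\|1_{\{z>b\}}u\|_X^\alpha\,\|e^{\lambda z}u\|_{L^\gamma L^r}+e^{\lambda b}T^{s/2}.
\]
Apply Lemma~\ref{carleman} and absorb the first term. We get
\[
\|e^{\lambda(z-b)}u\|_{L^\gamma(0,\lambda^2;L^r)}\lesssim\lambda^s .
\]
Letting $\lambda\to\infty$ shows that $u=0$ on $\{z>b\}$, contrary to $b<b_0$. Thus $u=0$ for $x_1>0$. By reflection, $u=0$ for $x_1<0$ too. This contradiction proves Theorem~\ref{T3} for nonreal $c$.

\subsection{The case of $c<0$}
We may take $c=-1$. The mass is now conserved when it is finite. By Lemma~\ref{compact}(ii), every minimal solution is global. Hence \eqref{const} holds whenever $|t'-t|\le LN(t)^{-2}$.

\begin{lem}\label{select}
There is a minimal solution with $N\le1$ on $\R$, and there is one with $N\ge1$ on $\R$.
\end{lem}

\begin{proof}
We use the doubling argument (see \cite{PQS}). Let $u$ be minimal, and let $t_k$ maximize $(k-|t|)N(t)^2$ on $[-k,k]$. The maximum $d_k$ tends to infinity. After normalizing $u$ at $t_k$, the new scale satisfies $N_k(t)^2\le d_k/(d_k-|t|)$ for $|t|<d_k$. A limit given by Lemma~\ref{compact}(i) has $N\le1$.

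Next we claim that for each $k$ there is $t_k$ such that $N(t)\ge N(t_k)/2$ for $|t-t_k|\le kN(t_k)^{-2}$. Otherwise, for some $k$, there are times $\tau_j$ with $N(\tau_{j+1})<N(\tau_j)/2$ and $|\tau_{j+1}-\tau_j|\le kN(\tau_j)^{-2}$. Then $|\tau_j-\tau_0|\le kN(\tau_j)^{-2}$, which contradicts \eqref{const} for large $j$. Normalize at $t_k$ and pass to a limit. The limit has $N\ge\frac12$, and we rescale it.
\end{proof}

\subsubsection{\textbf{Additional decay and regularity}}

\begin{lem}\label{gain}
Let $u$ be minimal, $0<\theta<1$ and $a_\theta>1$. Assume either
\[
m=0,\ N\ge1,\ \theta\le s,\qquad\text{or}\qquad m=1,\ N\le1,\ n\ge4 .
\]
Put $g=N^{m+\theta-s}\le1$. Then there is a bounded function $G$ such that
\[
\|\nabla^mu(t)\|_{p_\theta,\infty}\lesssim G(t),\qquad\|G\|_\omega\lesssim\|g\|_\omega ,
\]
uniformly in $t$ and in the weights $\omega$ of Lemma~\ref{max}.

Suppose in addition that $\int_Ig^2\lesssim(1+|I|)^\kappa$ for all $I$, where $0\le\kappa<1-\theta$. Then $\nabla^mu\in L^\infty(\R;L^2)$ and $\inf_t\|\nabla^mu(t)\|_2=0$.
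\end{lem}

\begin{proof}
Let $w=\delta_hu$ and $\phi(t)=\|\cL w(t)\|_{Y_\theta}$. Assume first that $\theta\le s$. Then $w\in L^\infty L^{p_\theta}$, so $\phi$ is bounded. By Lemma~\ref{compact}(ii), we may apply Lemma~\ref{linear}(ii). We claim that for every $\eta>0$,
\begin{equation}\label{key}
\phi(t)\le\eta\cM^3\phi(t)+C_\eta N(t)^{\theta-s}\min\{1,|h|N(t)\}.
\end{equation}
This inequality is invariant under the symmetries, so let $t=0$ and let $u$ be normalized. By compactness, $|u(0)|^\alpha\le V+R1_{B_R}$, with $\|V\|_{n/2}\le\eta$ and $R=R(\eta)$. By \eqref{holder} and \eqref{point},
\begin{equation}\label{key1}
\phi(0)\le C\eta\cM^2\phi(0)+C_R\|w(0)\|_{L^2(B_R\cup(B_R-h))}.
\end{equation}
The last norm is at most $C_R\|u(0)\|_p$. This proves the claim for $|h|\ge1$.

Let $|h|\le1$ and $\eta'>0$. We show that $w(0)=w'+w''$, where
\begin{equation}\label{split}
\|w'\|_{L^2(B_{R+2})}\le\eta'\cM^3\phi(0),\qquad\|\nabla w''\|_{L^\infty(B_{R+2})}\le C_{R,\eta'}\cM\phi(0).
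\end{equation}
By \eqref{wj}, the terms $w_j(0)$ with $|j|>L$ can be put into $w'$ if $L$ is large. The other terms involve $\cL w(t')$ only for $2^{-L}\le-t'\le2^{L+2}$. By Lemma~\ref{compact}(i), on this interval $\|u(t')\|_{L^p(|x|>R'-1)}\to0$ as $R'\to\infty$, uniformly over normalized minimal solutions. Hence
\[
\|1_{\{|x|>R'\}}\cL w(t')\|_{Y_\theta}\le o(1)\,\cM^2\phi(t').
\]
By the dispersive estimate, the contribution of this part can also be put into $w'$ if $R'$ is large. The remaining source is supported in $B_{R'}$, and its $L^1_{t,x}$ norm is at most $C_{L,R'}\cM\phi(0)$. Call its contribution $w''$. Differentiating the explicit kernel of $e^{it\Delta}$ gives the second bound in \eqref{split}.

Let $\psi_\lambda$ be a mollifier supported in $B_\lambda$, $\lambda\le1$. Then $\|\psi_\lambda*w(0)\|_\infty\le C_\lambda|h|$. Estimating $w(0)-\psi_\lambda*w(0)$ by \eqref{split}, we get
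\[
\|w(0)\|_{L^2(B_{R+1})}\le(2\eta'+C_{R,\eta'}\lambda)\cM^3\phi(0)+C_{R,\lambda}|h| .
\]
Insert this in \eqref{key1}, and choose first $\eta'$ and then $\lambda$ small. After renaming $\eta$, this proves \eqref{key}.

The last term of \eqref{key} is at most $C_\eta|h|^mg(t)$. Since $\phi$ is bounded, we may iterate \eqref{key} with a small fixed $\eta$. This gives
\[
\cM^2\phi\le|h|^mG,\qquad G=C_\eta\sum_{l\ge0}\eta^l\cM^{3l+2}g .
\]
The function $G$ is bounded, and $\|G\|_\omega\lesssim\|g\|_\omega$ by Lemma~\ref{max}. By \eqref{point}, $\|\delta_hu(t)\|_{p_\theta,\infty}\lesssim|h|^mG(t)$. If $m=0$, let $|h|\to\infty$, so that $\delta_hu(t)\rightharpoonup-u(t)$. If $m=1$, divide by $|h|$ and let $h\to0$. This proves the first assertion.

Under the additional hypothesis, $\int_IG^2\lesssim(1+|I|)^\kappa$. In particular $\inf G=0$. By \eqref{wj},
\[
|h|^{-m}\|\delta_hu(t)\|_2\lesssim\sum_j2^{j\theta/2}\min\{G(t),2^{-j(1-\kappa)/2}\}\lesssim G(t)^{1-\frac\theta{1-\kappa}}.
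\]
The same limits in $h$ prove the second assertion.

It remains to treat $m=1$ and $\theta>s$. The case $\theta=s$ gives $\nabla u\in L^\infty L^{p,\infty}$. By Bernstein's inequality, $u\in L^\infty(L^p\cap L^{2^*})$. So $\phi$ is bounded for every $\theta\in(s,1)$, and the proof above applies.
\end{proof}

\subsubsection{\textbf{The case of $\frac12\le s<1$}}
Take a minimal solution with $N\ge1$. If $s\ge\frac34$, choose $\theta\in(\frac12,\frac32-s)$, and take $g,G$ from Lemma~\ref{gain} with $m=0$. If $s<\frac34$, put $\theta=s$ and $g=G=1$. In both cases $\delta:=3-2s-2\theta>0$ and
\[
\|u(t)\|_{p_\theta,\infty}+\|f(u(t))\|_{Y_\theta}\lesssim G(t),\qquad\|G\|_\omega\lesssim\|g\|_\omega,\qquad g^2\le N^{3-4s}.
\]

As in \cite{CKSTT2,M1}, we apply \eqref{mor} with $\Phi=|x|$ and $v=P_{>\mu}u$. Write $u_\mu=P_{\le\mu}u$, $F=f(u)$ and $F_\mu=P_{\le\mu}F$. Then $\cL v=F-F_\mu$, and
\begin{gather*}
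\Pi=\tfrac\alpha r|u|^r-\re(\bar Fu_\mu)+\re(\bar F_\mu v),\qquad
\mathbf b=2\re(\bar v\nabla F_\mu-\bar F\nabla u_\mu),\\
\im(\bar v\cL v)=-\im(\bar u_\mu F+\bar vF_\mu).
\end{gather*}
The H\"older and Bernstein inequalities in Lorentz spaces give
\begin{gather*}
\int\big(|F||u_\mu|+|F_\mu||v|\big)\lesssim\mu^{2-2\theta}G^2,\\
\int|\mathbf b|\lesssim\mu^{3-2\theta}G^2 .
\end{gather*}
We have $\|v\|_2^2\lesssim\mu^{-2s}$. Hardy's inequality, and the boundedness of multiplication by $x/|x|$ on $\dot H^{1/2}$, give
\[
\int\frac{\varrho(x)}{|x-y|}\,dx+\Big|\int\frac{x-y}{|x-y|}\cdot\mathbf j(x)\,dx\Big|\lesssim\|v\|_{\dot H^{1/2}}^2\lesssim\mu^{1-2s}
\]
for all $y$. Integrating \eqref{mor} over a compact interval $I$, we obtain
\begin{equation}\label{mor1}
\int_I\iint\frac{|u(x)|^r|v(y)|^2}{|x-y|}\,dx\,dy\,dt\lesssim\mu^{1-4s}+\mu^\delta\int_IG^2 .
\end{equation}

To justify this computation, replace $u$, $v$, $F$ by $u^M=P_{\le M}u$, $v^M=u^M-u_\mu$, $f(u^M)$, and keep $u_\mu$ and $F_\mu$. All the bounds above are uniform in $M$. The equation for $v^M$ has the extra source
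\begin{equation}\label{eM}
e_M=P_{\le M}f(u)-f(u^M).
\end{equation}
By \eqref{persist}, $|h|^{-s}\|\delta_hu\|_{L^2(I;L^{2^*})}$ is bounded and tends to zero as $h\to0$. Since $|u|^\alpha\in L^\infty L^{n/2}$, it follows that
\[
\|e_M\|_{L^2(I;L^{a_1})}=o(M^{-s}),\qquad\|v^M\|_{L^2(I;W^{1,2^*})}=O(M^{1-s}).
\]
So the contribution of $e_M$ is $o(M^{1-2s})$, which tends to zero. Fatou's lemma gives \eqref{mor1}.

Now $\|u_\mu\|_\infty\lesssim\mu^{n/p}$ and $N\ge1$. By \eqref{lower}, for all small $\mu$ the left side of \eqref{mor1} is at least a fixed multiple of $\int_IN^{3-4s}\ge\int_Ig^2$. Taking $\omega(\ell)=1+\eta\ell$ with $\eta>0$, we get
\[
\|g\|_\omega^2\le C\mu^{1-4s}+C\mu^\delta\|g\|_\omega^2 ,
\]
with $C$ independent of $\mu$ and $\eta$. The norm is finite because $g\le1$. Fix $\mu$ small, absorb the last term, and let $\eta\to0$. We find that $g\in L^2(\R)$.

For $s<\frac34$ this is absurd, since $g=1$. For $s\ge\frac34$, Lemma~\ref{gain} with $\kappa=0$ gives $u\in L^\infty L^2$ and $\inf_t\|u(t)\|_2=0$. Conservation of mass then forces $u=0$, a contradiction.

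\subsubsection{\textbf{The case of $0<s<\frac12$}}
Here $n\ge4$. Take a minimal solution with $N\le1$. By Lemma~\ref{gain}, interpolation and the Sobolev inequality,
\begin{equation}\label{bounds}
\nabla u\in L^\infty L^b\ \ (2<b<2^*),\qquad u\in L^\infty L^b\ \ \Big(p\le b<\frac{2n}{n-4}\Big),
\end{equation}
where the last exponent is $\infty$ if $n=4$. In particular $u$ is bounded in $W^{1,r}\cap L^{2\alpha+2}$. Hence the error \eqref{eM} is bounded in $W^{1,r'}\cap L^2$, and tends to zero there for each $t$. We may therefore apply \eqref{mor} to $u^M$, with $\nabla\Phi$ compactly supported, and let $M\to\infty$. This amounts to taking $v=u$, $\Pi=\frac\alpha r|u|^r$ and $\mathbf b=0$.

Let $R\ge1$ and $\nabla\Phi=\chi(|x|/R)\,x/|x|$, where $\chi$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Put $\delta=\frac{1-2s}4$. By \eqref{bounds}, $\nabla u$ and $|u|^{r/2}$ are bounded in $L^{p_\delta}$. By Young's inequality, the quantity differentiated in \eqref{mor} is $O(R^{3s+\delta})$. The region $R\le|x-y|\le2R$ contributes at most
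\[
\frac CR\iint_{|x-y|\le2R}|u(y)|^2\big(|\nabla u|^2+|u|^r+R^{-2}|u|^2\big)(x)\lesssim R^{2s+2\delta-1}+R^{4s-3}\lesssim R^{-2\delta}
\]
in absolute value. The region $|x-y|\le R$ contributes nonnegatively. By \eqref{lower}, its contribution is at least a fixed multiple of $N^{3-4s}$ when $N\ge2/R$. When $N<2/R$, we have $N^{3-4s}\lesssim R^{-2\delta}$. For $|I|\ge1$, the choice $R=|I|^{1/2}$ therefore gives
\[
\int_IN^3\le\int_IN^{3-4s}\lesssim R^{3s+\delta}+|I|R^{-2\delta}\lesssim|I|^{1-\delta}.
\]

Choose $0<\theta<\delta/3$, and put $g=N^{1+\theta-s}$. Then $g^2\le N$, so H\"older's inequality gives $\int_Ig^2\lesssim(1+|I|)^{1-\delta/3}$. By Lemma~\ref{gain},
\[
\nabla u\in L^\infty(\R;L^2),\qquad\inf_t\|\nabla u(t)\|_2=0 .
\]
The energy $E(u)=\frac12\|\nabla u\|_2^2+\frac1r\|u\|_r^r$ is conserved. Indeed,
\[
\Big|\frac d{dt}E(u^M)\Big|=|\re\langle\partial_tu^M,e_M\rangle|\lesssim\|\nabla u\|_r\|\nabla e_M\|_{r'}+\|f(u)\|_2\|e_M\|_2 ,
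\]
and the right side tends to zero boundedly. Since $\|u\|_r^r\lesssim\|u\|_p^\alpha\|\nabla u\|_2^2$, we conclude that $E(u)=0$. So $u=0$, a contradiction. This completes the proof of Theorems~\ref{T3} and \ref{T2}. \qed

\end{document}
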